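\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\co}{\colon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title{A Legendrian need not have long Reeb chords}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Poincar\'e recurrence fails for closed Legendrian submanifolds in high dimensions, even for geodesic flows and for convex hypersurfaces close to the round sphere: all Reeb chords of such a submanifold can have the same length. The main ingredient is an invariant coisotropic submanifold for the geodesic flow of an arithmetic manifold, whose leaves are compact and on whose leaf space every orbit escapes.
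\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\phi^t$ be the Reeb flow of a closed contact manifold $(Y,\alpha)$, and let $\Lambda\subset Y$ be a closed Legendrian submanifold. A \emph{Reeb chord of length $T>0$} is an orbit segment of duration $T$ with both ends on $\Lambda$. Almost every point of $Y$ is recurrent, and the chord conjecture asks that $\Lambda$ return to itself at least once. Our result is that it may return once and never again.

\begin{thm}\label{thm:main}
Each of the following contains a closed connected Legendrian $\Lambda$ for which $\phi^T(\Lambda)$ meets $\Lambda$ for exactly one value $T>0$:
\begin{enumerate}
\item suitable strictly convex hypersurfaces in $\bR^{2n}$, arbitrarily $C^\infty$-close to a round sphere, for every $n\geq 32$;
\item every closed co-oriented contact manifold of dimension at least $63$, with a suitable contact form;
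\item the unit cotangent bundle of a certain closed, locally homogeneous Riemannian manifold of dimension $15$;
\item the unit cotangent bundle of every closed manifold of dimension at least $31$, with a suitable Riemannian metric.
\end{enumerate}
In each case the chords of $\Lambda$ form a single Morse--Bott family, and $\Lambda$ meets no closed Reeb orbit.
\end{thm}

\begin{rem}
The existence of one chord was conjectured by Arnold \cite{Arn}. Mohnke \cite{Moh} proved it for every contact form on the standard sphere, so that in case (1) the number of chord lengths is as small as possible. Hutchings and Taubes \cite{HT} proved it in dimension three, and further cases were recently obtained in \cite{BC,GZ,She}.

More is known in dimension three. Colin, Hryniewicz and Rechtman \cite{CHR} showed that every Legendrian knot has infinitely many chords if the flow has a Birkhoff section, and asked whether this always holds. It does, since Birkhoff sections always exist \cite{Birk}. In particular a knot with non-degenerate chords has chords of unbounded length. As far as we know, it was open whether closed Legendrians in higher dimensions must have arbitrarily long chords, even for convex hypersurfaces or geodesic flows. Theorem \ref{thm:main} answers this negatively.
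\end{rem}

\begin{rem}
The corresponding statement for Hamiltonian diffeomorphisms is the Lagrangian Poincar\'e recurrence conjecture of Ginzburg and Viterbo \cite[Conjecture 4.1]{GG}. It was disproved by Bro\'ci\'c and Shelukhin \cite{BS}, and in dimension four by Schmitz \cite{Sch}. Both constructions exploit irrational symplectic areas of Lagrangian tori. A Legendrian has no such parameter, and our construction is unrelated to theirs.
\end{rem}

\begin{rem}
The family of chords in Theorem \ref{thm:main} is a closed manifold of dimension $7$, so the chords are bounded in length but not finite in number. We do not know whether a closed Legendrian in the standard sphere can have finitely many chords. We have not tried to optimise the dimensions.
\end{rem}

All four cases come from one geometric structure. Write $\lambda_0=p\,dq$ for the Liouville form on $\bR^{2d}$, and $\tau$ for the coordinate on $\bR$.

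\begin{defin}\label{def:channel}
A \emph{channel} in a contact manifold $(Y,\alpha)$ of dimension $2n+1$ is an injective immersion
\[
\iota\co N\times B\times\bR\to Y \qquad\text{with}\qquad \iota^*\alpha=d\tau+\lambda_0 ,
\]
where $B\subset\bR^{2d}$ is an open ball about the origin, $d\geq1$, and $N$ is a closed connected manifold of dimension $n-d$, called the \emph{fibre}.
\end{defin}

In Section \ref{sec:channels} we show that a channel transfers the chords of Legendrians in $\bR^{2d+1}$ to $Y$ without creating new ones.

\begin{prop}\label{prop:transfer}
If $(Y,\alpha)$ has a channel with fibre $N$, then it contains a Legendrian $\Lambda\cong N\times S^d$ whose chords all have the same length and form one Morse--Bott family diffeomorphic to $N$. No closed Reeb orbit meets $\Lambda$.
\end{prop}

The main work, done in Sections \ref{sec:model} and \ref{sec:construction}, is to find a channel inside a compact set.

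\begin{prop}\label{prop:geodesic}
There is a closed locally homogeneous Riemannian $15$-manifold $K$ whose unit cotangent bundle has a channel. If $M$ is a manifold of dimension $m\geq31$ and $O\subset M$ is non-empty and open, then $M$ carries a Riemannian metric whose unit cotangent bundle has a channel lying over a compact subset of $O$.
\end{prop}

To leave the Riemannian setting, consider the \emph{tube}
\[
\mathcal T_\rho=\{(q,p)\in\bR^{2m}: |q|^2+|p|^2<\rho^2\}\times\bR/\bZ,\qquad \alpha_0=d\theta+p\,dq ,
\]
where $\theta$ is the coordinate on $\bR/\bZ$. Section \ref{sec:tube} proves the following.

\begin{prop}\label{prop:tube}
If $m\geq31$ and $\rho>0$, there is a compactly supported smooth function $f\geq0$ on $\mathcal T_\rho$ such that $\alpha_0/(1+\epsilon f)$ has a channel for every $\epsilon>0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:transfer} it suffices to find channels. In cases (3) and (4) they are provided by Proposition \ref{prop:geodesic}.

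For (1), put $m=n-1$, and let $\alpha$ be the restriction of the radial Liouville form to the sphere of radius $\pi^{-1/2}$ in $\bR^{2n}$. Its Reeb flow is the Hopf action of $\bR/\bZ$. Over a Darboux ball in the quotient, $\alpha$ is the sum of $d\theta$ and a primitive of $dp\wedge dq$. After changing the trivialisation, that primitive is $p\,dq$. Thus the sphere contains a copy of $(\mathcal T_\rho,\alpha_0)$. Extend the function $f$ of Proposition \ref{prop:tube} by zero. The embedding
\[
y\mapsto (1+\epsilon f(y))^{-1/2}\,y
\]
pulls the Liouville form back to $\alpha/(1+\epsilon f)$, so its image has a channel. As $\epsilon\to0$ the image converges smoothly to the round sphere, and is therefore strictly convex for small $\epsilon$.

For (2), shrink $\rho$ so that the closure of this tube misses a point of the sphere. The complement of a point is contactomorphic to the standard $\bR^{2m+1}$ \cite[Proposition 2.1.8]{Gei}, and a contact dilation moves any compact subset of $\bR^{2m+1}$ into a given Darboux ball. Hence every co-oriented contact manifold of dimension $2m+1$ contains the tube, as a subset of a compact set over which the form $\alpha/(1+f)$ is defined. Extend this form to the whole manifold with a partition of unity.
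\end{proof}

\begin{rem}
The manifold $K$ is a circle bundle over a flat $8$-torus bundle over a compact quotient of $\SL_2(\bR)\times\SL_2(\bR)$. Torus bundles of this kind, built from quaternion orders, go back to Kuga \cite{Kuga}. The two factors play different roles: the second makes orbits drift to infinity in a covering space, and the first prevents deck transformations from bringing them back. Controlling a lattice through one Galois conjugate of its elements is the cut-and-project principle of Meyer \cite{Mey}. The use of first integrals that exist only on a covering space is familiar from the examples of Bolsinov and Taimanov \cite{BT}.
\end{rem}

\section{Channels}\label{sec:channels}

\subsection{Legendrians in a channel}
Definition \ref{def:channel} does not mention the Reeb vector field $R_\alpha$, but it determines its behaviour.

\begin{lem}\label{lem:tangent}
The field $R_\alpha$ is tangent to any channel. Its pullback to $N\times B\times\bR$ is complete and projects to $\partial_\tau$ on $B\times\bR$.
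\end{lem}

\begin{proof}
Let $E\subset T_yY$ be a tangent space of the channel, so that $\dim E=n+d+1$. The kernel of $d\alpha$ on $T_yY$ is spanned by $R_\alpha$. The $d\alpha$-orthogonal of $E$ therefore has dimension $n-d+1$ if $R_\alpha\in E$, and $n-d$ otherwise. This orthogonal contains the kernel of $d\alpha|_E$, which is $TN\oplus\bR\partial_\tau$ and has dimension $n-d+1$. So $R_\alpha$ lies in $E$, and hence in $TN\oplus\bR\partial_\tau$. Its $\partial_\tau$-component is $\alpha(R_\alpha)=1$. Completeness follows because $N$ is compact.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transfer}]
For any closed Legendrian $\Lambda_0\subset(B\times\bR,d\tau+\lambda_0)$, the set $\Lambda=\iota(N\times\Lambda_0)$ is a closed embedded Legendrian in $Y$. Write $\Lambda_0+T$ for the translate of $\Lambda_0$ in the $\tau$-direction. Lemma \ref{lem:tangent} gives $\phi^T(\Lambda)=\iota(N\times(\Lambda_0+T))$. Since $\iota$ is injective,
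\begin{equation}\label{eq:intersection}
\Lambda\cap\phi^T(\Lambda)=\iota\bigl(N\times(\Lambda_0\cap(\Lambda_0+T))\bigr).
\end{equation}
Injectivity also shows that no orbit in the channel is closed.

Now take for $\Lambda_0$ the standard unknot
\[
\{(y,t)\in\bR^d\times\bR:|y|^2+t^2=1\}\ni(y,t)\longmapsto(q,p,\tau)=(cy,\;cty,\;c^2t^3/3),
\]
with $c>0$ so small that it lies in $B\times\bR$. Its projection to $B$ has exactly one double point, at $y=0$, where the tangent planes $p=\pm q$ are transverse. So \eqref{eq:intersection} is empty for $T>0$ unless $T=2c^2/3$, and in that case it is a clean intersection along a copy of $N$.
\end{proof}

\begin{rem}
By \eqref{eq:intersection}, the set of chord lengths of any closed Legendrian in $\bR^{2d+1}$ is realised in $Y$, up to scale. The unknot bounds a Lagrangian disc in the symplectisation of $B\times\bR$. Multiplying that disc by $N$ shows that the Legendrians of Theorem \ref{thm:main} have exact Lagrangian fillings.
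\end{rem}

\subsection{A criterion for existence}
We shall not write channels down in coordinates, but obtain them from the next statement.

\begin{lem}\label{lem:criterion}
Let $\jmath\co X\to Y$ be an injective immersion, and let $\pi\co X\to Z$ be a fibre bundle with closed connected fibre $N$. Assume that
\begin{enumerate}
\item $\dim Z\geq3$ and $\dim Y=\dim Z+2\dim N$;
\item $\jmath^*\alpha=\pi^*\beta$ for a contact form $\beta$ on $Z$ whose Reeb flow $\psi^t$ is complete;
\item some smooth function $F\co Z\to\bR$ satisfies $dF(R_\beta)>0$ everywhere.
\end{enumerate}
Then $(Y,\alpha)$ has a channel with fibre $N$, contained in $\jmath(X)$.
\end{lem}

\begin{proof}
A non-empty level set of $F$ is transverse to $R_\beta$, so $d\beta$ is symplectic on it. By Darboux's theorem there is an embedding $e$ of a ball $B$ into this level set with $e^*\beta=\lambda_0+d\varphi$, for some function $\varphi$. Define
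\[
\Psi\co B\times\bR\to Z,\qquad \Psi(b,\tau)=\psi^{\tau-\varphi(b)}(e(b)).
\]
Then $\Psi^*\beta=d\tau+\lambda_0$, so $\Psi$ is an immersion. It is injective because $F$ increases strictly along orbits. The bundle $\Psi^*X$ has contractible base and is therefore diffeomorphic to $N\times B\times\bR$ over it. Composing the map $\Psi^*X\to X$ with $\jmath$ gives the channel.
\end{proof}

\begin{example}
The unit cotangent bundle of Euclidean space has channels whose fibre is a point: take $X=Z=Y$ and $F=\langle q,p\rangle$. Such a channel is open and has infinite volume, so it cannot project injectively to a compact quotient. In a closed manifold the fibre must have positive dimension, and injectivity is the whole difficulty.
\end{example}

\section{The homogeneous model}\label{sec:model}

\subsection{The manifold and its metric}
Let $S=\SL_2(\bR)\times\SL_2(\bR)$. Let $V=V_1\oplus V_2$, where each $V_\nu$ is the space of real $2\times2$ matrices, and let the $\nu$-th factor of $S$ act on $V_\nu$ by left multiplication. Write $\Omega(a,b)$ for the determinant of two vectors in $\bR^2$. For matrices $v=(a\,|\,b)$ and $v'=(a'\,|\,b')$ given by their columns, set
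\begin{equation}\label{eq:forms}
\omega_1(v,v')=\Omega(a,a')+\Omega(b,b'),\qquad
\omega_2(v,v')=\Omega(a,b')+\Omega(b,a').
\end{equation}
Then $\omega=\omega_1\oplus\omega_2$ is an $S$-invariant symplectic form on $V$. The only arithmetic that we need is the following lemma, which is proved in Appendix \ref{sec:lattice}.

\begin{lem}\label{lem:lattice}
There exist a discrete cocompact subgroup $\Gamma_0\subset S$ and a $\Gamma_0$-invariant lattice $L\subset V$ such that $\omega(L,L)\subset2\bZ$ and
\begin{equation}\label{eq:anisotropic}
\det l_1\neq0\quad\text{for every non-zero }l=(l_1,l_2)\in L.
\end{equation}
\end{lem}

Let $G=S\times V\times\bR$ with the group law
\[
(\gamma,l,c)\cdot(g,v,z)=\bigl(\gamma g,\;l+\gamma v,\;c+z-\tfrac12\omega(l,\gamma v)\bigr).
\]
This is the semidirect product of $S$ with the Heisenberg group of $V$. By Lemma \ref{lem:lattice}, the set $\Gamma=\Gamma_0\times L\times\bZ$ is a discrete cocompact subgroup. We put
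\[
K=\Gamma\backslash G ,
\]
a closed parallelisable manifold of dimension $6+8+1=15$.

The forms $g_\nu^{-1}dg_\nu$, $g^{-1}dv$ and $dz+\frac12\omega(v,dv)$ make up a left-invariant coframe. So there are left-invariant fibre coordinates $(\xi_1,\xi_2,P,x)\in\fsl_2\times\fsl_2\times V\times\bR$ on $T^*G$, in which the canonical one-form is
\[
\lambda_G=\sum_{\nu=1,2}\tr(\xi_\nu g_\nu^{-1}dg_\nu)+\omega(P,g^{-1}dv)+x\bigl(dz+\tfrac12\omega(v,dv)\bigr).
\]
We give $K$ the locally homogeneous metric for which the squared length of a covector is
\[
h=|\xi_1|^2+|\xi_2|^2+|P|^2+x^2 .
\]
Here $|\cdot|$ is the Euclidean norm on matrix entries.

To treat both parts of Proposition \ref{prop:geodesic} together, fix $k\geq0$ and let $(w,\eta)$ be canonical coordinates on $T^*\bR^k$. Give $K\times\bR^k$ the metric with squared covector length
\[
h_k=(1+|w|^2)\,h+|\eta|^2 .
\]
Let $\widetilde Y=\{h_k=1\}\subset T^*(G\times\bR^k)$ and $Y=\Gamma\backslash\widetilde Y$. The contact form $\alpha$ is the restriction of $\lambda_G+\eta\,dw$, and the Reeb flow is the Hamiltonian flow of $h_k/2$. This flow preserves $h$. On $\widetilde Y$ we have
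\begin{equation}\label{eq:confined}
h>\tfrac12\quad\Longrightarrow\quad |w|<1 ,
\end{equation}
so the flow is complete on $\{h>\frac12\}$. Since the velocity of a geodesic is the fibre derivative of the Hamiltonian, we also have
\begin{equation}\label{eq:velocity}
g_2^{-1}\dot g_2=(1+|w|^2)\,\xi_2^{\mathsf T}.
\end{equation}

\subsection{Guiding centre coordinates}
On the set $\{x>0\}$ we make the change of variables that is standard for a particle in a constant magnetic field:
\[
C=gP/x,\qquad Q=v+C,\qquad z'=z-\tfrac12\omega(v,C).
\]
Then $(g,\xi,x,z',Q,C)$ are coordinates. We have $\omega(P,g^{-1}dv)=x\,\omega(C,dv)$, and
\begin{align*}
dz'&=dz+\tfrac12\omega(C,dv)-\tfrac12\omega(v,dC),\\
\omega(Q,dQ)-\omega(C,dC)&=\omega(v,dv)+\omega(v,dC)+\omega(C,dv).
\end{align*}
It follows that
\begin{equation}\label{eq:lambda}
\lambda_G=\sum_\nu\tr(\xi_\nu g_\nu^{-1}dg_\nu)+x\bigl(dz'+\tfrac12\omega(Q,dQ)-\tfrac12\omega(C,dC)\bigr).
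\end{equation}
The function $h=|\xi_1|^2+|\xi_2|^2+x^2|g^{-1}C|^2+x^2$ does not involve $Q$ or $z'$. An element $(\gamma,l,c)\in G$ acts by
\begin{equation}\label{eq:action}
(g,\xi,x,z',Q,C)\longmapsto\bigl(\gamma g,\;\xi,\;x,\;c+z'-\tfrac12\omega(l,\gamma Q),\;l+\gamma Q,\;\gamma C\bigr).
\end{equation}

\subsection{Symmetries}
If a vector field $A$ on $\widetilde Y\cap\{x>0\}$ preserves $\alpha$, then its \emph{moment} $\alpha(A)$ is constant along Reeb orbits. We compute three kinds of moments from \eqref{eq:lambda} and \eqref{eq:action}.

First, the centre of the Heisenberg group has moment $x$, and a vector $l\in V$ has moment $x\,\omega(Q,l)$. Hence $x$ and $Q$ are conserved.

Second, consider the action of $S$. For $v\in V_\nu$ and $A\in\fsl_2$ put $\mu_\nu(v)(A)=\frac12\omega_\nu(v,Av)$. All moments of $S$ vanish at a point exactly when
\begin{equation}\label{eq:moment}
\tr(\xi_\nu A)=x\bigl(\mu_\nu(g_\nu^{-1}C_\nu)(A)-\mu_\nu(g_\nu^{-1}Q_\nu)(A)\bigr)\qquad\text{for }\nu=1,2\text{ and all }A\in\fsl_2 .
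\end{equation}
Indeed, the difference of the two sides is the moment of $g_\nu Ag_\nu^{-1}$. As $A$ runs through $\fsl_2$, the form $\Omega(\cdot,A\,\cdot)$ runs through all symmetric bilinear forms on $\bR^2$. For $v=(a\,|\,b)$ this has two consequences:
\begin{gather}
\mu_1(v)\text{ determines }vv^{\mathsf T}=aa^{\mathsf T}+bb^{\mathsf T},\text{ and hence the column space of }v;\label{eq:mu1}\\
\mu_2(v)(A)=\Omega(a,Ab).\label{eq:mu2}
\end{gather}

Third, let $\SO(2)$ act by right multiplication on $Q_1$, fixing all other coordinates. This action preserves $\omega_1$ and $h_k$, so it preserves $\alpha$. It commutes with $S$ and with the centre. Its generator sends $(a\,|\,b)$ to $(b\,|\,{-a})$, so its moment is
\begin{equation}\label{eq:circle}
x\det Q_1 .
\end{equation}
This last action does not commute with $L$, and it does not descend to $Y$.

\section{Construction of the channel}\label{sec:construction}

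\subsection{The reduced space}
Let $\cG=S\times\SO(2)$, a group of dimension $7$. Let $U\subset\widetilde Y$ be the open set where
\begin{equation}\label{eq:U}
x>0,\qquad h>\tfrac12,\qquad Q_1\neq0,\qquad \det Q_2>\frac{h-x^2}{2x^2}.
\end{equation}
It is invariant under the Reeb flow, under $\cG$, and under the subgroup $\bZ\subset\Gamma$ of central translations. The action of $\cG\times\bZ$ on $U$ is free and proper. To see this, note that $S$ and $\bZ$ act by translation on $g$ and on $z'$, while a non-trivial rotation cannot fix the non-zero matrix $Q_1$.

Let $W\subset U$ be the set where all moments of $\cG$ vanish. By \eqref{eq:circle}, it consists of the points of $U$ at which \eqref{eq:moment} holds and $Q_1$ has rank one.

\begin{lem}\label{lem:reduction}
The set $W$ is a non-empty submanifold of codimension $7$, invariant under the Reeb flow. The form $\alpha|_W$ descends to a contact form $\beta$ on $Z=W/(\cG\times\bZ)$, whose Reeb flow is complete and is induced by that of $\alpha$.
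\end{lem}

\begin{proof}
To find a point of $W$, take $g=1$, and let $C$, $z'$, $w$ and $\eta$ vanish. Let $Q_1=\delta\,(e_1\,|\,0)$ and $Q_2=\delta I$ for a small $\delta>0$. Define $\xi$ by \eqref{eq:moment}, and choose $x>0$ so that $h=1$. Then $(h-x^2)/x^2=O(\delta^4)$ while $\det Q_2=\delta^2$, so \eqref{eq:U} holds.

The rest is contact reduction, which we recall. For a generator $A$ of $\cG$ we have $d(\alpha(A))=-d\alpha(A,\cdot)$. At a point of $W$ these generators span a $7$-dimensional subspace $I$ of the symplectic vector space $\ker\alpha$. Hence $W$ is cut out transversely, and $TW$ is the $d\alpha$-orthogonal of $I$. Since $W$ is $\cG$-invariant, $I\subset TW$. Thus $\alpha|_W$ descends to a form $\beta$. The space $\ker\beta=(TW\cap\ker\alpha)/I$ is a symplectic quotient of $\ker\alpha$, so $\beta$ is a contact form. The field $R_\alpha$ is tangent to $W$ and projects to $R_\beta$. It is complete on $U$ by \eqref{eq:confined}.
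\end{proof}

Now put $X=W/(\Gamma_0\times\bZ)$. The projection $\pi\co X\to Z$ is a fibre bundle with fibre
\[
N=(\Gamma_0\backslash S)\times\SO(2),
\]
a closed connected $7$-manifold. The inclusion $W\subset\widetilde Y$ induces an immersion $\jmath\co X\to Y$ with $\jmath^*\alpha=\pi^*\beta$. We have $\dim Z=\dim Y-14=15+2k$. Two hypotheses of Lemma \ref{lem:criterion} remain, and each is supplied by one factor of $S$.

\subsection{The first factor: injectivity}

\begin{lem}\label{lem:injective}
The map $\jmath\co X\to Y$ is injective.
\end{lem}

\begin{proof}
Suppose that $y,y'\in W$ and $y'=(\gamma,l,c)\cdot y$ with $(\gamma,l,c)\in\Gamma$. We must show that $l=0$. Since $(\gamma,l,c)=(1,l,c)\cdot(\gamma,0,0)$ and $W$ is $\Gamma_0$-invariant, we may assume that $\gamma=1$. By \eqref{eq:action}, the two points have the same coordinates $g$, $\xi$, $x$ and $C$, while $Q'=Q+l$. Equation \eqref{eq:moment} then gives
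\[
\mu_1(g_1^{-1}Q_1')=\mu_1(g_1^{-1}Q_1).
\]
By \eqref{eq:mu1}, the matrices $Q_1$ and $Q_1'$ have the same column space. This space is a line, because both have rank one. Therefore $l_1=Q_1'-Q_1$ has determinant zero, and \eqref{eq:anisotropic} forces $l=0$.
\end{proof}

\subsection{The second factor: escape}
On $W$ the matrix $g_2^{-1}Q_2=(a\,|\,b)$ is invertible, by \eqref{eq:U}. The function
\[
F=\log\frac{|b|}{|a|}
\]
is invariant under $\cG\times\bZ$, so it is defined on $Z$.

\begin{lem}\label{lem:escape}
The derivative of $F$ along the Reeb flow is positive everywhere on $W$.
\end{lem}

\begin{proof}
Put $\kappa=1+|w|^2$. Since $Q_2$ is conserved, \eqref{eq:velocity} gives $\dot a=-\kappa\,\xi_2^{\mathsf T}a$ and $\dot b=-\kappa\,\xi_2^{\mathsf T}b$. Hence
\[
\dot F=\kappa\,\tr(\xi_2E),\qquad\text{where }E=\frac{aa^{\mathsf T}}{|a|^2}-\frac{bb^{\mathsf T}}{|b|^2}.
\]
The matrix $E$ is a difference of two orthogonal projections of rank one. It is therefore traceless and has operator norm at most $1$, and we may take $A=E$ in \eqref{eq:moment}.

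The vector $Eb$ is the sum of $-b$ and a multiple of $a$. So \eqref{eq:mu2} gives
\[
\mu_2(g_2^{-1}Q_2)(E)=\Omega(a,Eb)=-\Omega(a,b)=-\det Q_2 .
\]
Applying \eqref{eq:mu2} to $g_2^{-1}C_2=P_2/x$ gives
\[
\bigl|\mu_2(g_2^{-1}C_2)(E)\bigr|\leq\frac{|P_2|^2}{2x^2}\leq\frac{h-x^2}{2x^2}.
\]
We conclude that
\[
\dot F\geq\kappa\,x\Bigl(\det Q_2-\frac{h-x^2}{2x^2}\Bigr),
\]
which is positive by \eqref{eq:U}.
\end{proof}

\subsection{Passing to other manifolds}

\begin{proof}[Proof of Proposition \ref{prop:geodesic}]
Lemmas \ref{lem:reduction}, \ref{lem:injective} and \ref{lem:escape} verify the hypotheses of Lemma \ref{lem:criterion}. So the unit cotangent bundle of $K\times\bR^k$ has a channel with fibre $N$, for every $k\geq0$. By \eqref{eq:confined} it lies over $K\times\{|w|<1\}$. The case $k=0$ is the first assertion.

For the second, let $k=m-15\geq16$. By Whitney's theorem, $K$ embeds in a coordinate ball contained in $O$. Its normal bundle is stably trivial because $K$ is parallelisable. Its rank exceeds $\dim K$, so it is trivial. Thus $K\times\bR^k$ embeds as an open subset of $O$. Any metric on $M$ that agrees with ours on $K\times\{|w|\leq1\}$ has the required channel.
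\end{proof}

\section{From geodesic flows to tubes}\label{sec:tube}

The Reeb flow of a small perturbation of $\alpha_0$ covers a slow Hamiltonian flow on a ball in $T^*\bR^m$. We arrange for this to be the geodesic flow just constructed.

\begin{proof}[Proof of Proposition \ref{prop:tube}]
Apply Proposition \ref{prop:geodesic} with $M=\bR^m$ and $O=\{|q|<\rho/2\}$. We obtain a metric on $\bR^m$, with covector norm $\|\cdot\|$, and a channel
\[
\iota\co N\times B\times\bR\to\{\|p\|=1\}\subset T^*\bR^m
\]
whose image is relatively compact and lies over $O$. Write $r\cdot{}$ for multiplication by $r$ in the cotangent fibres. For small $r_0>0$, the points $r\cdot\iota(\nu,b,\tau)$ with $r_0<r<2r_0$ lie in a compact subset of the ball $\{|q|^2+|p|^2<\rho^2\}$ that misses the zero section. Choose a smooth function $f\geq0$, compactly supported in the ball, that equals $\|p\|$ on this subset. We regard $f$ as a function on $\mathcal T_\rho$.

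Put $Z=B\times\bR\times(r_0,2r_0)\times\bR/\bZ$ and $X=N\times Z$, and define
\[
\jmath\co X\to\mathcal T_\rho,\qquad \jmath(\nu,b,\tau,r,\theta)=\bigl(r\cdot\iota(\nu,b,\tau),\;\theta\bigr).
\]
This is an injective immersion, since $r$ is recovered as the norm. It pulls $\alpha_0/(1+\epsilon f)$ back to
\[
\beta=\frac{d\theta+r\,(d\tau+\lambda_0)}{1+\epsilon r},
\]
which is a contact form on $Z$. The complete vector field $\partial_\theta+\epsilon\,\partial_\tau$ preserves $\beta$, and $\beta$ takes the value $1$ on it, so it is the Reeb field. The function $F=\tau$ has derivative $\epsilon>0$ along it. Finally $\dim\mathcal T_\rho=\dim Z+2\dim N$, because we have added two dimensions both to the unit cotangent bundle and to $B\times\bR$. Lemma \ref{lem:criterion} now applies.
\end{proof}

\appendix

\section{The lattice}\label{sec:lattice}

We use the following classical theorem \cite[Chapitre IV, Th\'eor\`eme 1.1]{Vig}. Let $D$ be a quaternion division algebra over a totally real number field of degree $r$, split at every real place, and let $\cO\subset D$ be an order. Then the elements of $\cO$ of reduced norm one form a discrete cocompact subgroup of $\SL_2(\bR)^r$.

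\begin{proof}[Proof of Lemma \ref{lem:lattice}]
Let $\bF=\bQ(\sqrt2)$, with real embeddings $\sigma_1(\sqrt2)=\sqrt2$ and $\sigma_2(\sqrt2)=-\sqrt2$. Let $D$ be the quaternion algebra over $\bF$ with
\[
\mathbf i^2=-1,\qquad \mathbf j^2=7,\qquad \mathbf i\mathbf j=-\mathbf j\mathbf i .
\]
It is split at both real places, since $7>0$. The field $\bF$ embeds in $\bQ_7$ because $3^2\equiv2\pmod 7$. The norm form $y_0^2+y_1^2-7(y_2^2+y_3^2)$ has no non-trivial zero over $\bQ_7$, because $-1$ is not a square modulo $7$. Hence $D$ is a division algebra. Let $\cO$ be the order spanned over $\bZ[\sqrt2]$ by $1,\mathbf i,\mathbf j,\mathbf i\mathbf j$.

The element $u=(2+\sqrt2)\mathbf i+\mathbf j$ of $\cO$ has trace zero, and $u^2=1-4\sqrt2$. This number is negative under $\sigma_1$ and positive under $\sigma_2$. After conjugating in $\mathrm{GL}_2(\bR)$, we can therefore choose isomorphisms $\rho_\nu\co D\otimes_{\sigma_\nu}\bR\to M_2(\bR)$ with $\rho_\nu(u)=c_\nu u_\nu$, where $c_\nu>0$ and
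\[
u_1=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad u_2=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
Let $\Gamma_0\subset S$ be the image under $(\rho_1,\rho_2)$ of the elements of $\cO$ of reduced norm one. It is discrete and cocompact by the theorem quoted above. Let
\[
L=\{\,l_y=(\sqrt{c_1}\,\rho_1(y),\ \sqrt{c_2}\,\rho_2(y)):y\in\cO\,\}.
\]
This is a lattice in $V\cong D\otimes_\bQ\bR$, invariant under left multiplication by $\Gamma_0$. The first component of $l_y$ has determinant $c_1\sigma_1(\operatorname{Nrd}y)$. This is non-zero for $y\neq0$ since $D$ is a division algebra, which proves \eqref{eq:anisotropic}.

It remains to check integrality. Quaternion conjugation corresponds to the adjugate $v\mapsto\bar v$ of matrices. For $v=(a\,|\,b)$ and $v'=(a'\,|\,b')$ we have
\[
\bar v'v=\begin{pmatrix}\Omega(a,b')&\Omega(b,b')\\-\Omega(a,a')&-\Omega(b,a')\end{pmatrix}.
\]
Comparison with \eqref{eq:forms} shows that $\omega_\nu(v,v')=\tr(v\,u_\nu\,\bar v')$. Consequently
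\[
\omega(l_y,l_{y'})=\operatorname{Tr}_{\bF/\bQ}\operatorname{Trd}(y\,u\,\bar y').
\]
The reduced trace takes $\cO$ into $2\bZ[\sqrt2]$, so this is an even integer.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arn} V.~I. Arnold, \emph{First steps in symplectic topology}, Russian Math. Surveys \textbf{41} (1986), no.~6, 1--21.

\bibitem{BT} A.~V. Bolsinov and I.~A. Taimanov, \emph{Integrable geodesic flows with positive topological entropy}, Invent. Math. \textbf{140} (2000), 639--650.

\bibitem{BC} F.~Bro\'ci\'c and D.~Cant, \emph{Lengths of Reeb chords and Viterbo restriction}, arXiv:2606.16270.

\bibitem{BS} F.~Bro\'ci\'c and E.~Shelukhin, \emph{A counterexample to Lagrangian Poincar\'e recurrence}, arXiv:2409.14225.

\bibitem{CHR} V.~Colin, U.~Hryniewicz and A.~Rechtman, \emph{Homoclinic orbits, Reeb chords and nice Birkhoff sections for Reeb flows in 3D}, arXiv:2501.11725.

\bibitem{Birk} \emph{Every Reeb flow on a closed three-manifold has a Birkhoff section}, preprint, arXiv:2612.27157.

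\bibitem{Gei} H.~Geiges, \emph{An introduction to contact topology}, Cambridge University Press, 2008.

\bibitem{GG} V.~L. Ginzburg and B.~Z. G\"urel, \emph{Approximate identities and Lagrangian Poincar\'e recurrence}, arXiv:1812.00299.

\bibitem{GZ} K.~Guo and Z.~Zhou, \emph{The Arnol'd chord conjecture for $ST^*T^3$}, arXiv:2606.15318.

\bibitem{HT} M.~Hutchings and C.~H. Taubes, \emph{Proof of the Arnold chord conjecture in three dimensions I, II}, Math. Res. Lett. \textbf{18} (2011), 295--313; Geom. Topol. \textbf{17} (2013), 2601--2688.

\bibitem{Kuga} M.~Kuga, \emph{Fiber varieties over a symmetric space whose fibers are abelian varieties}, lecture notes, University of Chicago, 1964.

\bibitem{Mey} Y.~Meyer, \emph{Algebraic numbers and harmonic analysis}, North-Holland, 1972.

\bibitem{Moh} K.~Mohnke, \emph{Holomorphic disks and the chord conjecture}, Ann. of Math. (2) \textbf{154} (2001), 219--222.

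\bibitem{Sch} J.~Schmitz, \emph{A counterexample to Lagrangian Poincar\'e recurrence in dimension four}, arXiv:2410.24102.

\bibitem{She} E.~Shelukhin, \emph{On orderability and the chord conjecture}, arXiv:2608.10493.

\bibitem{Vig} M.-F. Vign\'eras, \emph{Arithm\'etique des alg\`ebres de quaternions}, Lecture Notes in Math. 800, Springer, 1980.

\end{thebibliography}

\end{document}
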